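\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A uniform bound for orthogonal exponentials on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fuglede proved that every family of mutually orthogonal exponentials on the unit ball of $\R^d$, $d\ge2$, is finite. It has remained open, even for the disk, whether such families can be arbitrarily large. We prove that their size is bounded in terms of $d$ alone. The disk carries fewer than $10^4$ mutually orthogonal exponentials. In dimension $d$ there are at most $d^{O(d)}$, and at most $1000d^4$ if the frequencies are well separated. In contrast, we construct smooth symmetric convex bodies, arbitrarily close to the ball, for which no uniform bound holds.
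\end{abstract}

\maketitle

\section{Introduction}

A set $\Lambda\subset\R^d$ is \emph{orthogonal} for a convex body $K$ if the functions $e^{2\pi i\ip{\lambda}{x}}$, $\lambda\in\Lambda$, are pairwise orthogonal in $L^2(K)$. Equivalently, $\widehat{1_K}(\lambda-\lambda')=0$ for all distinct $\lambda,\lambda'\in\Lambda$. For the unit ball this Fourier transform is $|\xi|^{-d/2}J_{d/2}(2\pi|\xi|)$. Orthogonality then means that all nonzero distances in $2\pi\Lambda$ are zeros of the Bessel function $J_{d/2}$.

\subsection*{Previous results}
Fuglede stated in 1974 that orthogonal sets for the disk are finite \cite{F74}, and later proved this for the ball in every dimension $d\ge2$ \cite{F01}. A regular simplex gives an orthogonal set of size $d+1$, and he conjectured that this is the maximum. However, no bound independent of $\Lambda$ was known in any dimension $d\ge 2$. The existence of such a bound is recorded as an open problem in \cite{IK,Kol,BKKP}. The survey \cite[\S5]{Kol} notes that it appears to depend on the algebraic relations among Bessel zeros.

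The known bounds depend on the scale of $\Lambda$. For the disk, $\#(\Lambda\cap[-R,R]^2)$ was shown to be $O(R)$ by Iosevich and Jaming \cite{IJ}, $O(R^{2/3})$ by Iosevich and Kolountzakis \cite{IK}, and $O_\epsilon(R^{3/5+\epsilon})$ by Zakharov \cite{Za}. It is also shown in \cite{IK} that $\#\Lambda=O(t)$, where $t$ is the least distance in $\Lambda$. The best result so far is due to Binyamini, Kiro, Kozma and Pila \cite{BKKP}. Using o-minimal point counting and functional transcendence, they proved
\[
\#(\Lambda\cap[-R,R]^d)=O_{d,\epsilon}(R^\epsilon)
\]
for all $d\ge2$, with a power of $\log R$ in place of $R^\epsilon$ for odd $d$. They also derived the bound $d+1$ for odd $d\ge3$ from Schanuel's conjecture.

\subsection*{New results}
We prove uniform boundedness unconditionally in every dimension.

\begin{theorem}\label{ball}
There is an absolute constant $C$ such that the following hold for every $d\ge2$ and every orthogonal set $\Lambda$ for the unit ball of $\R^d$.
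\begin{enumerate}
\item[(a)] $\#\Lambda\le d^{Cd}$.
\item[(b)] If all nonzero distances in $\Lambda$ are at least $d^C$, then $\#\Lambda\le1000d^4$.
\item[(c)] If $d=2$, then $\#\Lambda<10^4$.
\end{enumerate}
\end{theorem}

The order of the Bessel function need not be tied to the dimension.

\begin{theorem}\label{bessel}
Let $d\ge2$, and let $\nu\ge0$ be rational with $\nu\ne1/2$. A subset of $\R^d$ whose nonzero distances are all zeros of $J_\nu$ has at most $C(d,\nu)$ elements.
\end{theorem}

Taking $\nu=d/2-1$ gives a uniform bound for orthogonal exponentials in $L^2(S^{d-1})$ when $d\ne3$. The exception $\nu=1/2$ is necessary, since the positive zeros of $J_{1/2}$ are the positive multiples of $\pi$.

Both theorems come from a statement in distance geometry. Write $\|x\|$ for the distance from $x\in\R$ to the nearest integer.

\begin{theorem}\label{main}
Let $d\ge2$ and $H\ge2$, and let $\gamma\in\R$ satisfy $|\gamma|\le H$ and $\|\gamma\|\ge1/H$. Put $T=(100dH)^4$. Suppose that every nonzero distance $r$ in a set $X\subset\R^d$ satisfies $r\ge T$ and
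\begin{equation}\label{hyp}
|r^2+\gamma-q^2|\le Hr^{-2}\qquad\text{for some integer }q\ge0 .
\end{equation}
Then $\#X\le1000d^4$.
\end{theorem}

For the ball, \eqref{hyp} holds for $X=8\Lambda$ with $\gamma=4(d^2-1)/\pi^2$. Thus the only arithmetic fact needed for uniform boundedness is the irrationality of $\pi^2$.

Iosevich and Rudnev \cite{IR} proved that orthogonal sets are finite for every smooth symmetric convex body of positive curvature, provided $d\not\equiv1\pmod 4$. As pointed out in \cite{IJ}, their proof leaves open whether these sets can be arbitrarily large. We show that they can.

\begin{theorem}\label{smooth}
For every $d\ge2$ there are origin-symmetric convex bodies in $\R^d$ with $C^\infty$ boundary and positive curvature, arbitrarily $C^\infty$-close to the unit ball, each of which has orthogonal sets of every finite size.
\end{theorem}

We do not prove the conjectured sharp bound $d+1$. We also do not treat irrational orders $\nu$, for which \cite{BKKP} gives an $R^\epsilon$ bound.

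\subsection*{Outline}
The proof of Theorem~\ref{main} has three parts.
\begin{enumerate}
\item A set whose distances lie between $t$ and a fixed power of $t$ has $O(d)$ points (\S2). This is an approximate form of the rank and integrality arguments used for odd distances in \cite{GRS} and for two-distance sets in \cite{LRS}.
\item The distances from any one point occupy only $O(d)$ such ranges (\S3). This is the main step. As in Erd\H os's argument for integer distances \cite{Er} and its adaptations in \cite{IR,IK}, we start from the differences of the distances to a remote point. We then use still more remote points to control the second-order term.
\item Triangles that are far apart have almost orthogonal area bivectors, so there are at most $\binom d2$ of them (\S4).
\end{enumerate}
Conditions like \eqref{hyp}, with the error term deleted, were studied in the plane in \cite{IJ}.

In \S\S2--5 we fix $d,H,\gamma,T$ as in Theorem~\ref{main} and call a set \emph{admissible} if it satisfies the hypothesis of that theorem. For distinct points $x,y$ of an admissible set, $q(x,y)$ denotes the integer in \eqref{hyp} for $r=|x-y|$. Since $|r^2-q^2|\le2H$, we have
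\begin{equation}\label{near}
|r-q|\le2H/r .
\end{equation}
A set is \emph{$t$-separated} if its nonzero distances are all at least $t$.

\section{Points at comparable scales}

\begin{lemma}\label{det}
Let $0<\eta<\|\gamma\|$, $D\ge1$ and $N\ge d+2$. Suppose that $x_1,\dots,x_N\in\R^d$ satisfy
\[
|x_i-x_j|\le D,\qquad \big\||x_i-x_j|^2+\gamma\big\|\le\eta^2/N\qquad(i\ne j).
\]
Then
\begin{equation}\label{detineq}
(2\eta)^{N-d-2}\,(3ND^2/\eta)^{d+2}\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
The statement depends only on $\gamma$ modulo $1$, so assume $|\gamma|\le1/2$. Consider the matrix $B=(|x_i-x_j|^2+\gamma)_{i,j}$. Its rows are combinations of the vectors $(1)_j$, $(|x_j|^2)_j$ and the $d$ vectors of coordinates of the $x_j$. Hence $B$ has rank at most $d+2$. Its operator norm is at most $2ND^2$. By hypothesis
\[
B=M+\gamma I+E,
\]
where $M$ is an integer matrix with zero diagonal and $E$ has operator norm at most $\eta^2$.

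By Dirichlet's theorem there are integers $a,b$ with $1\le b\le1/\eta$ and $|b\gamma-a|\le\eta$. Since $\eta<\|\gamma\|$, the number $a/b$ is not an integer. Every rational eigenvalue of $M$ is an integer, so $\det(bM+aI)$ is a nonzero integer.

The difference $(bM+aI)-bB=(a-b\gamma)I-bE$ has operator norm at most $2\eta$. Therefore at least $N-d-2$ singular values of $bM+aI$ are at most $2\eta$, and all are at most $2ND^2/\eta+2\eta\le3ND^2/\eta$. Their product is at least $1$.
\end{proof}

\begin{corollary}\label{onescale}
If $t\ge T$, an admissible set whose nonzero distances lie in $[t,t^{31}]$ has at most $127(d+2)$ points.
\end{corollary}

\begin{proof}
Otherwise take $N=127(d+2)+1$ of its points, $D=t^{31}$ and $\eta=\frac12t^{-1/2}$. Since $t\ge T$, we have $\eta<1/H$, $Ht^{-2}\le\eta^2/N$ and $6N\le t^{1/2}$. So Lemma~\ref{det} applies. But the left side of \eqref{detineq} is at most $t^{-(N-d-2)/2+63(d+2)}=t^{-1/2}<1$.
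\end{proof}

\section{Each point sees few scales}

\begin{lemma}\label{chain}
Let $L=3d+3$. There is no admissible set of distinct points $y_0,y_1,\dots,y_L$ for which the distances $R_k=|y_k-y_0|$ satisfy $R_{k+1}\ge R_k^{10}$ for $1\le k<L$.
\end{lemma}

\begin{proof}
Suppose there is one, and translate so that $y_0=0$. We use throughout that, for $k\ge1$,
\[
R_k\ge T>100\max(L,H^2),\qquad \prod_{j=1}^kR_j\le R_k^{10/9}.
\]
Put $\theta_l=y_l/R_l$ and $q_l=q(0,y_l)$, and define the integers
\[
a_{il}=q_l-q(y_i,y_l)\qquad(1\le i<l\le L).
\]
By \eqref{near} and the triangle inequality, $|a_{il}|\le2R_i$. Apply \eqref{hyp} to the distances $R_l$ and $|y_l-y_i|\ge R_l/2$, and subtract. This gives
\begin{equation}\label{second}
2\ip{y_i}{y_l}=2q_la_{il}+R_i^2-a_{il}^2+e_{il},\qquad |e_{il}|\le5HR_l^{-2}.
\end{equation}
Since $|q_l-R_l|\le1/2$, it follows that
\begin{equation}\label{first}
|\ip{y_i}{\theta_l}-a_{il}|\le3R_i^2/R_l .
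\end{equation}

\smallskip\noindent
\emph{Step 1: most columns of $(a_{il})$ are combinations of later columns.}
For $2\le l\le L$ consider the integer matrix
\[
A_l=(a_{im})_{1\le i<l,\ l\le m\le L}.
\]
Each of its minors has absolute value at most $\prod_{i<l}(2LR_i)\le R_{l-1}^3$. Call $l$ \emph{free} if the column of $A_l$ with index $l$ is not in the span of the other columns. If $l$ is not free, Cramer's rule gives rational numbers $\lambda_m$ with
\begin{equation}\label{lambda}
a_{il}=\sum_{m>l}\lambda_ma_{im}\quad(1\le i<l),\qquad \sum_{m>l}|\lambda_m|\le R_{l-1}^4 .
\end{equation}

We claim that at most $d$ indices are free. Let $l$ be free. From the columns of $A_l$ with index $m>l$, choose a basis of their span. Adjoin column $l$, and choose a nonzero maximal minor of the resulting matrix. Let $n_i$ be the cofactors of column $l$ in this minor, with $n_i=0$ for unused rows. These integers satisfy
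\[
\sum_{i<l}|n_i|\le R_{l-1}^4,\qquad \sum_{i<l}n_ia_{il}\ne0,\qquad \sum_{i<l}n_ia_{im}=0\quad(m>l).
\]
Put $u_l=\sum_{i<l}n_iy_i$. Using \eqref{first} for $m\ge l$ and the Cauchy--Schwarz inequality for $m<l$, we obtain
\[
|\ip{u_l}{y_l}|\ge R_l-3R_{l-1}^6>3LR_{l-1}^6,\qquad |\ip{u_l}{y_m}|\le3R_{l-1}^6\quad(m\ne l).
\]
So the matrix $(\ip{u_l}{y_m})$, with $l$ and $m$ running over the free indices, is strictly diagonally dominant and hence invertible. Its rank is at most $d$, which proves the claim.

\smallskip\noindent
\emph{Step 2: an accurate linear relation.}
Put $V_0=\{0\}$. For $k=1,\dots,L-1$ in turn, call $k$ a \emph{jump} if
\[
\operatorname{dist}(y_k,V_{k-1})>R_{k+1}^{-3}.
\]
Set $V_k=V_{k-1}+\R y_k$ if $k$ is a jump, and $V_k=V_{k-1}$ otherwise. There are at most $d$ jumps, and $1$ is a jump. Among the $3d+1$ indices $2\le k\le L-1$ we can therefore fix one such that
\[
k-1\text{ and }k\text{ are not jumps, and }k+1\text{ is not free.}
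\]
Write $S=R_{k-1}$, $R=R_k$ and $Z=R_{k+1}$, so that $R\ge S^{10}$ and $Z\ge R^{10}$. Let $J$ be the set of jumps less than $k$. Then $1\in J\subset\{1,\dots,k-2\}$. Projecting $y_k$ orthogonally onto $V_{k-1}$ gives
\[
y_k=\sum_{i\in J}\mu_iy_i+w,\qquad |w|\le Z^{-3}.
\]
The vectors $y_j$, $j\in J$, span a parallelepiped of volume at least $\prod_{j\in J}R_{j+1}^{-3}$ in $V_{k-1}$. By Cramer's rule and Hadamard's inequality,
\[
|\mu_i|\le R\prod_{j\in J}R_jR_{j+1}^3\le RS^5,\qquad\text{so}\qquad 1+\sum_{i\in J}|\mu_i|\le RS^6 .
\]
For a real sequence $f=(f_i)_{i\in J\cup\{k\}}$ define $\Delta f=f_k-\sum_{i\in J}\mu_if_i$. Then
\begin{gather}
|\Delta f|\le RS^6\max_{i\in J\cup\{k\}}|f_i|,\qquad |f_k|\le|\Delta f|+RS^6\max_{i\in J}|f_i|,\label{D1}\\
|\Delta f|\le Z^{-3}|v|\qquad\text{if } f_i=\ip{y_i}{v}\text{ for a fixed }v\in\R^d.\label{D2}
\end{gather}

\smallskip\noindent
\emph{Step 3: $\Delta$ almost annihilates the first-order and second-order terms separately.}
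For $i\in J\cup\{k\}$ put
\[
b_i=a_{i,k+1},\qquad p_i=R_i^2-b_i^2 .
\]
If $m\ge k+2$, then $R_m\ge Z^{10}$, and \eqref{first}, \eqref{D1} and \eqref{D2} give
\[
|\Delta (a_{im})_i|\le Z^{-3}+RS^6\cdot3R^2/R_m\le2Z^{-3}.
\]
Since $k+1$ is not free, \eqref{lambda} yields
\begin{equation}\label{Db}
|\Delta b|\le2R^4Z^{-3}.
\end{equation}
By \eqref{second} we have $p_i=2\ip{y_i}{y_{k+1}}-2q_{k+1}b_i-e_{i,k+1}$. As $q_{k+1}\le2Z$, we conclude that
\begin{equation}\label{Dp}
|\Delta p|\le(2+8R^4+5HRS^6)Z^{-2}\le Z^{-1}.
\end{equation}

\smallskip\noindent
\emph{Step 4: $y_k$ and $y_{k+1}$ are almost parallel.}
For $i\in J$ we have $|p_i|\le3R_{k-2}^2$. Hence \eqref{D1} and \eqref{Dp} give
\[
|R^2-b_k^2|=|p_k|\le 1+3RS^6R_{k-2}^2\le RS^7,
\]
and so $|b_k|\ge R-S^7$. Let $\sigma\in\{\pm1\}$ be the sign of $b_k$. By \eqref{first},
\[
\ip{\theta_k}{\sigma\theta_{k+1}}\ge\frac{|b_k|-1}{R}\ge1-\frac{2S^7}{R}.
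\]
Thus $|\theta_k-\sigma\theta_{k+1}|\le2S^{-3/2}$. For $i\in J$, two more applications of \eqref{first} give
\[
|a_{ik}-\sigma b_i|\le2R_iS^{-3/2}+6R_i^2/R<1 .
\]
Both numbers are integers, so
\begin{equation}\label{same}
a_{ik}=\sigma b_i\qquad(i\in J).
\end{equation}

\smallskip\noindent
\emph{Step 5: $\gamma$ is too close to an integer.}
Consider the sequence
\[
f_i=2\ip{y_i}{y_k}-2\sigma q_kb_i-p_i\qquad(i\in J\cup\{k\}).
\]
For $i\in J$, \eqref{second} and \eqref{same} show that $f_i=e_{ik}$, so $|f_i|\le5HR^{-2}$. By \eqref{D2}, \eqref{Db} and \eqref{Dp},
\[
|\Delta f|\le2RZ^{-3}+8R^5Z^{-3}+Z^{-1}\le2/Z .
\]
Now \eqref{D1} gives $|f_k|\le2/Z+5HS^6/R$. On the other hand,
\[
f_k=R^2-2\sigma q_kb_k+b_k^2
\]
differs from $R^2$ by an integer, and $\|R^2+\gamma\|\le HR^{-2}$ by \eqref{hyp}. Therefore
\[
\|\gamma\|\le 2/Z+5HS^{-4}+HR^{-2}<1/H,
\]
a contradiction.
\end{proof}

\begin{corollary}\label{windows}
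Let $X\subset\R^d$ be a finite set whose nonzero distances all satisfy \eqref{hyp}, and let $z\in X$. The distances $|x-z|$, $x\in X$, that are at least $T$ are covered by at most $3d+2$ intervals $[R,R^{10})$ with $R\ge T$.
\end{corollary}

\begin{proof}
Choose the intervals successively, each starting at the least such distance not yet covered. If there were at least $3d+3$ intervals, then $z$ and points realizing the first $3d+3$ left endpoints would form a $T$-separated, hence admissible, set. This contradicts Lemma~\ref{chain}.
\end{proof}

\section{Distant triangles}

We give $\bigwedge^2\R^d$ its usual inner product,
\[
\ip{u_1\wedge u_2}{v_1\wedge v_2}=\det(\ip{u_i}{v_j})_{i,j=1,2}.
\]
Then $|u_1\wedge u_2|$ is twice the area of the triangle with vertices $0,u_1,u_2$.

\begin{lemma}\label{area}
If $x,x+u_1,x+u_2$ are distinct points of an admissible set, then $|u_1\wedge u_2|\ge1$.
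\end{lemma}

\begin{proof}
Writing $q-r=(q^2-r^2)/(q+r)$ and using \eqref{hyp} and \eqref{near}, we get
\[
|q-r-\gamma/(2r)|\le2H^2r^{-3}.
\]
Let $r_1\le r_2\le r_3$ be the sides of the triangle, and put $\delta=r_1+r_2-r_3\ge0$. Modulo $1$, the number $\delta$ is within $6H^2r_1^{-3}$ of
\[
-\frac\gamma2\Big(\frac1{r_1}+\frac1{r_2}-\frac1{r_3}\Big).
\]
This expression has absolute value between $1/(2Hr_1)$ and $H/r_1$. As $r_1\ge T$, it follows that $\delta\ge\|\delta\|\ge1/(4Hr_1)$. Heron's formula states that
\begin{equation}\label{heron}
4|u_1\wedge u_2|^2=(r_1+r_2+r_3)(r_2+r_3-r_1)(r_1+r_3-r_2)\,\delta .
\end{equation}
The right side is at least $r_1^3\delta\ge4$.
\end{proof}

For an array $(f_{ij})_{0\le i,j\le2}$, write $\partial f_{ij}=f_{ij}-f_{i0}-f_{0j}+f_{00}$. The next lemma does not assume that the distances are at least $T$.

\begin{lemma}\label{mixed}
Let $x,y\in\R^d$ and $D=|x-y|>0$. Let $u_0=v_0=0$, $|u_1|,|u_2|\le\rho$ and $|v_1|,|v_2|\le\rho'$, where $\rho+\rho'\le D/2$. Suppose that the nine distances $r_{ij}=|(x+u_i)-(y+v_j)|$ satisfy \eqref{hyp} with integers $q_{ij}$.
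\begin{enumerate}
\item[(a)] We have $|\partial r_{ij}|\le2\rho\rho'/D$.
\item[(b)] If all $\partial q_{ij}$ vanish, then, with $\varepsilon=8H/D^2$,
\[
|\ip{u_1\wedge u_2}{v_1\wedge v_2}|\le4\rho\rho'\varepsilon+2\varepsilon^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Hessian of the Euclidean norm at $w\neq0$ has operator norm $1/|w|$. For $0\le s,t\le1$ we have $|x-y+su_i-tv_j|\ge D/2$. Integrating the mixed derivative in $s$ and $t$ proves (a).

In (b) we can write $q_{ij}=q_{00}+a_i+b_j$ with $a_0=b_0=0$. Then $\partial(q^2)_{ij}=2a_ib_j$, while $\partial(r^2)_{ij}=-2\ip{u_i}{v_j}$. By \eqref{hyp},
\[
|\ip{u_i}{v_j}+a_ib_j|\le\varepsilon .
\]
So the matrix $(\ip{u_i}{v_j})_{i,j=1,2}$, whose entries are at most $\rho\rho'$ in absolute value, is entrywise within $\varepsilon$ of a singular matrix. This gives the bound on its determinant.
\end{proof}

Let $X$ be a finite set with at least three points. For $x\in X$, let $\rho(x)$ be the least radius for which the closed ball about $x$ contains at least three points of $X$, counting $x$. We shall use the following observation:
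\begin{equation}\label{half}
\begin{gathered}
\text{if $Y\subset X$ and $\rho(x)\ge t$ for all $x\in Y$, then}\\
\text{$Y$ has a $t$-separated subset of size at least $\#Y/2$.}
\end{gathered}
\end{equation}
Indeed, each point of $Y$ is at distance less than $t$ from at most one other point.

\begin{corollary}\label{centres}
Suppose that $X$ is admissible, and that $z_1,\dots,z_n\in X$ satisfy $|z_i-z_j|\ge\max(\rho(z_i),\rho(z_j))^3$ for $i\ne j$. Then $n\le\binom d2$.
\end{corollary}

\begin{proof}
Let $\xi_i$ be the wedge product of the vectors from $z_i$ to two other points of $X$ within distance $\rho(z_i)$. By Lemma~\ref{area}, $|\xi_i|\ge1$.

For $i\ne j$ apply Lemma~\ref{mixed} to the two triangles, with $\rho=\rho'=\max(\rho(z_i),\rho(z_j))\ge T$ and $D\ge\rho^3$. By part (a) and \eqref{near}, the integers $\partial q$ have absolute value at most $2/\rho+16H/D<1$, so they vanish. Part (b) gives
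\[
|\ip{\xi_i}{\xi_j}|\le48H\rho^{-4}<d^{-2}.
\]
If $n>\binom d2$, then $\binom d2+1$ of the $\xi_i$ would have a strictly diagonally dominant Gram matrix and so be linearly independent. This is impossible in $\bigwedge^2\R^d$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We may assume that $X$ is finite and has at least three points. Go through its points in nondecreasing order of $\rho$. Declare $x$ a \emph{centre} if $|x-z|\ge\rho(x)^3$ for every centre $z$ chosen earlier. Otherwise assign $x$ to a centre $z$ with $|x-z|<\rho(x)^3$. By Corollary~\ref{centres} there are at most $\binom d2$ centres.

Fix a centre $z$ and one of the at most $3d+2$ intervals $[R,R^{10})$ given by Corollary~\ref{windows}. Let $Y$ be the set of points $x$ assigned to $z$ with $|x-z|\in[R,R^{10})$, and put $t=\max(T,R^{1/3})$. Every $x\in Y$ has $\rho(x)\ge t$, and $Y$ has diameter at most $2R^{10}\le t^{31}$. By \eqref{half} and Corollary~\ref{onescale}, $\#Y\le254(d+2)$. Summing over centres and intervals,
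\[
\#X\le\binom d2\big(1+254(d+2)(3d+2)\big)\le1000d^4 .
\]
This proves the theorem. \qed

\section{Bessel zeros}

We need a form of McMahon's expansion with explicit dependence on the order. We include a proof, which uses the classical Liouville and Pr\"ufer transformations. Recall that for $\nu\ge0$ all positive zeros of $J_\nu$ exceed $2$ \cite[\S10.21]{DLMF}.

\begin{lemma}\label{zeros}
Let $\nu\ge0$, $g=\nu^2-\frac14$ and $\omega=(g^2+2|g|)/3$. For every positive zero $\beta$ of $J_\nu$ there is an integer $m$ such that
\[
\Big|\sqrt{\beta^2+g}-\pi\Big(m+\frac\nu2-\frac14\Big)\Big|\le\omega\beta^{-3}.
\]
\end{lemma}

\begin{proof}
The function $u(x)=\sqrt x\,J_\nu(x)$ satisfies $u''+(1-g/x^2)u=0$. For $x\ge2$ put
\[
s=\sqrt{x^2+g},\qquad h=(ds/dx)^{-1/2}=(1+g/x^2)^{1/4},
\]
and write $u(x)=h(x)U(s)$. Substitution gives $U''+(1+W)U=0$, where
\[
W=-\frac{g^2}{x^4}+\Big(1+\frac g{x^2}\Big)\frac{h''(x)}{h(x)}
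=\frac1{x^4}\Big(\frac{3g}4\cdot\frac{2x^2+g}{x^2+g}-g^2\Big).
\]
The quantity $(ds/dx)^2=x^2/(x^2+g)$ is at most $1$ if $g\ge0$, and at most $16/15$ if $-1/4\le g<0$. In both cases
\[
|W|\,\frac{ds}{dx}\le(g^2+2|g|)\,x^{-4}.
\]
Write $U=P\sin\vartheta$ and $U'=P\cos\vartheta$ with $P>0$. Then
\[
\vartheta'=1+W\sin^2\vartheta,\qquad(\log P)'=-W\sin\vartheta\cos\vartheta .
\]
So $P$ tends to a positive limit, $\vartheta-s$ tends to a limit $c$, and $|\vartheta-s-c|\le\omega x^{-3}$. The standard asymptotic formula
\[
u(x)=\sqrt{2/\pi}\,\sin(x-\nu\pi/2+\pi/4)+o(1)
\]
shows that $c\equiv\pi/4-\nu\pi/2\pmod{2\pi}$. At a zero of $J_\nu$ we have $\vartheta\in\pi\Z$, and the lemma follows.
\end{proof}

Now let $\nu$ be rational, and choose a positive integer $b$ with $b(\nu/2-1/4)\in\Z$. Put
\[
r=\frac{b\beta}\pi,\qquad \gamma=\frac{b^2g}{\pi^2},\qquad q=b\,\Big|m+\frac\nu2-\frac14\Big| .
\]
Lemma~\ref{zeros} gives
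\begin{equation}\label{squared}
|r^2+\gamma-q^2|\le\Big(\frac b\pi\Big)^4\omega\Big(2\sqrt{1+g/\beta^2}+\omega\beta^{-4}\Big)r^{-2}\le C_0\,b^4(1+\nu)^8r^{-2},
\end{equation}
where $C_0$ is an absolute constant.

\begin{proof}[Proof of Theorem~\ref{bessel}]
Let $X$ be the given set, dilated by $b/\pi$. Since $g$ is a nonzero rational number, $\gamma$ is irrational. Put
\begin{equation}\label{Hdef}
H=\max\big(2,\ |\gamma|,\ \|\gamma\|^{-1},\ C_0b^4(1+\nu)^8\big),\qquad T=(100dH)^4 .
\end{equation}
By Theorem~\ref{main}, every $T$-separated subset of $X$ has at most $1000d^4$ points. The balls of radius $T$ about the points of a largest such subset cover $X$. Since $X$ is $\frac12$-separated, comparing volumes shows that each of these balls contains at most $(4T+1)^d$ points of $X$. Hence
\begin{equation}\label{total}
\#X\le1000d^4(4T+1)^d ,
\end{equation}
which depends only on $d$ and $\nu$.
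\end{proof}

\begin{proof}[Proof of Theorem~\ref{ball}(a) and (b)]
Apply the preceding proof to $2\pi\Lambda$ with $\nu=d/2$ and $b=4$. Then $X=8\Lambda$ and $\gamma=n/\pi^2$, where $n=4(d^2-1)$. Inequality \eqref{total} is already an explicit bound depending only on $d$.

To estimate its growth we use that the irrationality exponent of $\pi^2$ is less than $6$ \cite{Zu}. Thus there is $c>0$ with $|\pi^2-n/k|\ge ck^{-6}$ for all positive integers $n,k$. If $k$ is the integer nearest to $\gamma$, then $1\le k\le n$, and
\[
\|\gamma\|=\frac{k}{\pi^2}\Big|\frac nk-\pi^2\Big|\ge c\,\pi^{-2}n^{-5}.
\]
So the numbers $H$ and $T$ in \eqref{Hdef} are at most $d^{C_1}$ for an absolute constant $C_1$. Part (a) now follows from \eqref{total}, and part (b) from Theorem~\ref{main}.
\end{proof}

\section{An explicit bound for the disk}

\begin{proof}[Proof of Theorem~\ref{ball}(c)]
We may assume that $X=8\Lambda$ is finite and has at least three points. Here $\nu=1$, $b=4$, $\omega=11/16$ and $\gamma=12/\pi^2=1.2158\ldots$. The first positive zero of $J_1$ exceeds $3.83$. By Lemma~\ref{zeros} and the first inequality in \eqref{squared}, every nonzero distance $r$ in $X$ satisfies \eqref{hyp} with $H=5$, and moreover
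\begin{equation}\label{diskdata}
r>4.8,\qquad q\equiv1\pmod4,\qquad 0<q-r<0.15 .
\end{equation}
For the last inequality, note that $0<q^2-r^2<1.44$ and $q+r>9.6$. Since $\|\gamma\|>1/5$, the results of \S\S2--4 apply with $d=2$, $H=5$ and $T=10^{12}$.

We first show that
\begin{equation}\label{rhorho}
|x-y|\le\rho(x)\rho(y)\qquad(x,y\in X).
\end{equation}
For any three distinct points of $X$, the number $\delta=r_1+r_2-r_3\ge0$ is within $0.3$ of an integer congruent to $1$ modulo $4$. Hence $\delta\ge0.7$, and \eqref{heron} gives $4|u_1\wedge u_2|^2\ge2r_3^2r_1\delta\ge4r_3^2$. So $|u_1\wedge u_2|>4.8$.

Suppose that $D=|x-y|>\rho(x)\rho(y)$. Then $D>23$ and $\rho(x)+\rho(y)<D/2$. Apply Lemma~\ref{mixed} to the triangles formed by each of $x,y$ with its two nearest neighbours. By part (a) and \eqref{diskdata}, each $\partial q_{ij}$ is a multiple of $4$ of absolute value less than $3$, hence zero. Part (b) gives
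\[
|\ip{u_1\wedge u_2}{v_1\wedge v_2}|\le160/D+3200/D^4<8 .
\]
But $\bigwedge^2\R^2$ is one-dimensional, so the left side exceeds $4.8^2$. This proves \eqref{rhorho}.

Choose $z\in X$ with $\rho(z)$ minimal. By \eqref{rhorho}, $\rho(x)\ge|x-z|^{1/2}$ for all $x\in X$. We count three classes of points, which together cover $X$.

\smallskip\noindent
\emph{Points with $\rho(x)<300$.}
By \eqref{rhorho}, their mutual distances are less than $300^2$. We use the positive definiteness of $J_0$, as Konyagin did for distances far from the integers \cite{Kon}. The error bounds for Hankel's expansion \cite[\S10.17(iii)]{DLMF} give
\[
\big|\sqrt{\pi s/2}\,J_0(s)-\cos(s-\pi/4)\big|\le0.01\qquad(s\ge15).
\]
By \eqref{diskdata},
\[
\cos(\pi r-\pi/4)=-\cos\big(\pi/4+\pi(q-r)\big)\le-\cos(0.4\pi)<-0.3 .
\]
Hence $J_0(\pi r)\le-1/(8\sqrt r)<-1/2400$ for every nonzero distance $r$ in this class. The function $J_0(\pi|x|)$ is the Fourier transform of the uniform probability measure on a circle. If the class has $N$ points, summing over all ordered pairs of them therefore gives
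\[
0\le\sum_{x,y}J_0(\pi|x-y|)\le N-\frac{N(N-1)}{2400}.
\]
So $N\le2401$.

\smallskip\noindent
\emph{Points with $\rho(x)\ge300$ and $|x-z|<10^{12}$.}
If there were $360$ of these, \eqref{half} would give a $300$-separated set of $N=180$ of them. Lemma~\ref{det} applies with $\eta=1/10$ and $D=2\cdot10^{12}$, because $5/300^2=\eta^2/N$. But the left side of \eqref{detineq} is
\[
5^{-176}(2.16\cdot10^{28})^4<10^{-123}\cdot10^{114}<1 .
\]
So there are fewer than $360$ such points.

\smallskip\noindent
\emph{Points with $|x-z|\ge10^{12}$.}
By Corollary~\ref{windows}, their distances from $z$ lie in at most eight intervals $[R,R^{10})$ with $R\ge10^{12}$. Fix one, and put $t=R^{1/2}\ge10^6$. If it accounted for $800$ points, \eqref{half} would give a $t$-separated set of $N=400$ of them. Lemma~\ref{det} applies with $\eta=\frac12t^{-1/2}$ and $D=2t^{20}$. But the left side of \eqref{detineq} is $t^{-198}(9600\,t^{40.5})^4<1$. So this class has fewer than $6400$ points.

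\smallskip
Altogether $\#X\le2401+360+6400<10^4$.
\end{proof}

\section{Smooth convex bodies with no uniform bound}

An even smooth function $h$ on $S^{d-1}$ that is sufficiently $C^2$-close to $1$ is the support function of an origin-symmetric convex body $K_h$ with smooth boundary and positive curvature. Let $\kappa_h(\theta)$ be the Gaussian curvature at the boundary point with outer normal $\theta$. The function $\widehat{1_{K_h}}$ is real and even. The stationary phase formula (\cite{He}, \cite[\S7.7]{Ho}) states that, for $r\ge1$,
\begin{equation}\label{herz}
\widehat{1_{K_h}}(r\theta)=\frac{r^{-(d+1)/2}}{\pi\sqrt{\kappa_h(\theta)}}\Big[\sin\Big(2\pi rh(\theta)-\frac{\pi(d-1)}4\Big)+O(r^{-1})\Big].
\end{equation}
The error term is uniform for $\theta\in S^{d-1}$ and for $h$ in any $C^\infty$-compact family of such functions.

\begin{proof}[Proof of Theorem~\ref{smooth}]
Fix an integer $m\ge2$ and a small $\epsilon>0$. We construct a suitable $h$ with $\|h-1\|_{C^m}\le\epsilon$.

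Choose pairwise disjoint sets $S_2,S_3,\dots$ of positive integer powers of $2$ with $\#S_n=n$. Put
\[
F_n=\{(s,s^2,0,\dots,0):s\in S_n\}\subset\R^d .
\]
List as $v_1,v_2,\dots$ the difference vectors within the sets $F_n$, one for each unordered pair, and put $\theta_j=v_j/|v_j|$. The slopes $s+s'$ of these vectors are distinct positive integers. Hence the points $\pm\theta_j$ are distinct, and each is isolated among them. So there are even smooth functions $\phi_j$ on $S^{d-1}$ with $\phi_j(\theta_j)=1$ and $\phi_j(\theta_i)=0$ for $i\ne j$.

Put $\epsilon_j=\epsilon2^{-j}/\|\phi_j\|_{C^{m+j}}$. For $t=(t_j)$ in the compact product space $[-1,1]^{\mathbb N}$, define
\[
h_t=1+\sum_{j\ge1}t_j\epsilon_j\phi_j .
\]
The map $t\mapsto h_t$ is continuous into $C^\infty(S^{d-1})$, so its image is compact. Also $\|h_t-1\|_{C^m}\le\epsilon$ and $h_t(\theta_j)=1+t_j\epsilon_j$.

For each $n$ choose $D_n$ so large that, for every difference vector $v_j$ of $F_n$, the number $r_j=D_n|v_j|$ has two properties: $r_j\epsilon_j\ge1$, and the error term in \eqref{herz} at $r=r_j$ has absolute value less than $1$ for every $h_t$. Define the continuous functions
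\[
f_j(t)=\widehat{1_{K_{h_t}}}(r_j\theta_j).
\]
In formula \eqref{herz} for $f_j$, the argument of the sine depends only on $t_j$, and it ranges over an interval of length at least $4\pi$. Hence there are $t_j^-<t_j^+$ in $[-1,1]$ such that $f_j(t)<0$ whenever $t_j=t_j^-$ and $f_j(t)>0$ whenever $t_j=t_j^+$, whatever the other coordinates are.

Fix $N$ and set $t_j=0$ for $j>N$. The Poincar\'e--Miranda theorem, applied on the box $\prod_{j\le N}[t_j^-,t_j^+]$, shows that $f_1,\dots,f_N$ have a common zero. By compactness, all the $f_j$ have a common zero $t$. For the body $K_{h_t}$, each $D_nF_n$ is then an orthogonal set of size $n$.
\end{proof}

\end{document}
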